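\documentclass[11pt,letterpaper]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{claim}{Claim}[section]

\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\MI}{\mathbb{I}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\on}{\mathrm{ON}}
\newcommand{\off}{\mathrm{OFF}}

\title{Optimal Ratio of Streaming and Preemptive Matching\\ with Two-sided Vertex Arrivals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that the optimal approximation ratio of single-pass semi-streaming matching under two-sided (or general) vertex arrivals is $\Gamma^*\approx 0.526$. This is the optimal competitive ratio of fractional online matching in the same model, and we show that preemption does not improve it either. The negative results come from a general reduction, which turns any hard distribution for online bipartite vertex cover into a streaming lower bound for matching and preserves the arrival model.
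\end{abstract}

\section{Introduction}
\label{sec:intro}

Online matching has three standard arrival models. Under \emph{one-sided vertex arrivals}~\cite{KVV90}, one side of a bipartite graph is given in advance, and the optimal competitive ratio is $1-1/e$. Under \emph{edge arrivals}, the optimal ratio is $1/2$~\cite{GKMSW19}. Between them lies the model of Wang and Wong~\cite{WW15}, in which every vertex arrives together with its edges to earlier vertices. It is called \emph{two-sided} for bipartite graphs and \emph{general vertex arrivals} otherwise. Wang and Wong gave a fractional algorithm with competitive ratio
\[
\Gamma^* := \max_{k\ge 1} \frac{1}{\left( \frac{k+1}{2}\right)^{\frac{k+1}{2k}} \left( \frac{k-1}{2}\right)^{\frac{k-1}{2k}}+1} \approx 0.526~,
\]
and Tang~\cite{Tang26} recently proved that this ratio is optimal.

These bounds concern algorithms whose decisions are irrevocable. Two well-studied models drop that requirement. A \emph{preemptive} algorithm may discard edges that it matched earlier. A \emph{semi-streaming} algorithm~\cite{FKMSZ05} need not maintain a matching at all: it reads an $n$-vertex graph once with $n\cdot\mathrm{polylog}(n)$ bits of memory, and chooses its matching at the end.

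For one-sided arrivals, the optimal semi-streaming ratio is $1-1/e$, by Goel, Kapralov, and Khanna~\cite{GKK12} and Kapralov~\cite{Kap13}. For edge arrivals, Assadi, Jiang, and Xiang~\cite{AJX26a,AJX26b} showed that both the semi-streaming and the preemptive ratios are $1/2$. Their instances are not presented in a vertex arrival order. To our knowledge, the best streaming impossibility bound for two-sided arrivals was the bound $1-1/e$ inherited from the one-sided case. We settle this remaining case.

\begin{theorem}
\label{thm:stream}
Fix $\eps>0$ and consider single-pass streaming algorithms under general vertex arrivals.
\begin{enumerate}[(a)]
\item An algorithm that finds a $(\Gamma^*+\eps)$-approximate maximum matching with probability at least $\eps$ needs $n^{1+\Omega(1/\log\log n)}$ bits of memory, even on bipartite graphs with known sides.
\item A deterministic algorithm finds a $(\Gamma^*-\eps)$-approximate maximum matching with $O(\eps^{-2} n\log(n/\eps))$ bits of memory, even on non-bipartite graphs.
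\end{enumerate}
For minimum vertex cover in bipartite graphs, (a) holds with ratio $1/\Gamma^*-\eps$, and (b) holds with ratio $1/\Gamma^*+\eps$.
\end{theorem}

\begin{theorem}
\label{thm:preempt}
For every $\eps>0$, no preemptive algorithm, fractional or randomized, is $(\Gamma^*+\eps)$-competitive for two-sided online bipartite matching.
\end{theorem}

Theorem~\ref{thm:preempt} is tight for fractional algorithms by~\cite{WW15}. It contains the theorem of~\cite{Tang26}, which our proof does not use. As Table~\ref{tab:ratios} shows, the optimal ratio is now known in all nine settings, and it depends only on the arrival model. We do not determine the optimal ratio of \emph{integral} online algorithms under two-sided arrivals, with or without preemption. For those algorithms, Theorem~\ref{thm:preempt} is only an impossibility result.

\begin{table}[ht]
\centering
\begin{tabular}{l|ccc}
Arrival model & Fractional online & Fractional preemptive & Semi-streaming\\ \hline
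One-sided & $1-1/e$ \cite{KVV90} & $1-1/e$ \cite{KVV90} & $1-1/e$ \cite{GKK12,Kap13}\\
Two-sided, general & $\Gamma^*$ \cite{WW15,Tang26} & $\Gamma^*$ (Theorem~\ref{thm:preempt}) & $\Gamma^*$ (Theorem~\ref{thm:stream})\\
Edge & $1/2$ \cite{GKMSW19} & $1/2$ \cite{AJX26b} & $1/2$ \cite{AJX26b}
\end{tabular}
\caption{Optimal ratios for maximum matching.}
\label{tab:ratios}
\end{table}

Our main tool is a \emph{lifting theorem} (Theorem~\ref{thm:lift}). If a distribution over bipartite inputs rules out competitive ratio $\rho$ for online vertex cover, then its blow-ups rule out ratio $1/\rho$ for semi-streaming matching and for preemptive matching. The theorem assumes nothing else about the distribution. For example, it derives Kapralov's bound $1-1/e$ from the classical lower bound for ski rental~\cite{KMMO94}.

\subsection{Related Work}

See~\cite{HTW24} for a survey of online matching. Tang and Zhang~\cite{TZ24} gave a second fractional algorithm with ratio $\Gamma^*$, and Gamlath et al.~\cite{GKMSW19} gave an integral algorithm with ratio $1/2+\Omega(1)$.

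The streaming bounds in~\cite{GKK12,Kap13,Kap21} adapt particular hard instances of online matching, such as that of Epstein et al.~\cite{ELSW13}. Assadi, Jiang, and Xiang~\cite{AJX26a} replaced these instances by combinatorial objects called blueprints. Tang and Zhang~\cite{TZ26} then used blueprints to prove that online vertex cover has ratio $2$ under edge arrivals. Our reduction goes in the other direction, from online vertex cover to streaming. Like the earlier streaming bounds, it hides the useful edges in one of many nearly orthogonal directions. This device is due to Fischer et al.~\cite{FLNRRS02}, and was developed for streaming in~\cite{GKK12,Kap13,AJX26a}.

To apply the lifting theorem, we need a two-sided distribution for online vertex cover with ratio close to $1/\Gamma^*\approx1.901$. The bounds $1.753$ of~\cite{WW15} and $1.824$ of Lu~\cite{Lu26} do not suffice, so we construct such a distribution. Like theirs, it consists of growing complete bipartite graphs. It borrows two ideas from~\cite{AJX26b}: the two sides follow mirrored gambler's ruin walks, and a losing vertex is classified by the maximum of its walk.

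\section{Preliminaries}
\label{sec:prelim}

We write $\nu(G)$ and $\tau(G)$ for the sizes of a maximum matching and a minimum vertex cover of $G$.

A preemptive algorithm maintains a fractional matching. It assigns a value to each edge when the edge is revealed, and may afterwards decrease this value but never increase it. It may be randomized, against an oblivious adversary, and its memory is unlimited. A streaming algorithm keeps $s$ bits between consecutive items of the stream, and computes its output from its final state. Its local computation is unrestricted, and in the lower bounds it has free access to a random string. It \emph{succeeds} if its output is a feasible solution for the input graph with the required size.

\paragraph{The Difficulty of Revocable Decisions.}
The adversary of~\cite{Tang26} punishes an algorithm that matches an edge $(u,v)$ too heavily by later supplying new neighbors for both $u$ and $v$. A preemptive algorithm can drop $(u,v)$ and use the new edges, and a streaming algorithm can store all three. We therefore need a graph with a large matching in which \emph{all} the edges that the algorithm is likely to retain share one small vertex cover.

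\paragraph{Online Vertex Cover.}
Fix a finite vertex set $V=L\cup R$. A \emph{$T$-round input} is a sequence $(E_1,\dots,E_T)$ of disjoint sets of edges between $L$ and $R$. After seeing $E_t$, an online cover algorithm buys some vertices, so that the vertices bought so far cover $E_1\cup\dots\cup E_t$. For a distribution $\cD$ over such inputs, let $\on(\cD)$ be the minimum expected number of vertices bought by a deterministic algorithm. Randomization cannot lower this value. Let $\off(\cD):=\E[\tau(E_1\cup\dots\cup E_T)]$.

A \emph{blow-up of $\cD$} is a $T$-round input on a vertex set $V\times X$, possibly with additional isolated vertices, with the following property. Whenever round $t$ contains an edge between $(u,x)$ and $(v,x')$, some input in the support of $\cD$ has $(u,v)\in E_t$. The rounds are presented in order, and the edges within a round may follow any ordering of the vertex pairs fixed in advance.

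\begin{theorem}[Lifting]
\label{thm:lift}
Let $\rho\ge1$ and $\eps>0$, and suppose that $\on(\cD)>\rho\cdot\off(\cD)$. The following statements hold even if the input $G$ is promised to be a blow-up of $\cD$.
\begin{enumerate}[(i)]
\item No preemptive algorithm is $1/\rho$-competitive.
\item A single-pass algorithm that finds a matching of size at least $\nu(G)/\rho$ with probability at least $\eps$ needs $n^{1+\Omega(1/\log\log n)}$ bits.
\item The same space bound holds for finding a vertex cover of size at most $\rho\cdot\tau(G)$.
\end{enumerate}
The hidden constant depends only on $\cD$, $\rho$, and $\eps$.
\end{theorem}

We call $\cD$ \emph{two-sided} if each vertex has a fixed arrival round such that, in every input in the support, each edge of $E_t$ joins a vertex of round $t$ to a vertex of an earlier round. A blow-up of a two-sided distribution is a valid vertex arrival instance: the copies of the vertices of round $t$ arrive one by one during round $t$.

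\paragraph{Roadmap.}
Section~\ref{sec:math} collects identities for the function used by Wang and Wong. Section~\ref{sec:cover} uses them to build a two-sided distribution with $\on/\off$ close to $1/\Gamma^*$. Section~\ref{sec:lift} proves the lifting theorem, and can be read independently. Section~\ref{sec:alg} gives the streaming algorithm, and Section~\ref{sec:main} combines the pieces.

\section{Mathematical Facts}
\label{sec:math}

The logarithm of $\left(\frac{k+1}{2}\right)^{\frac{k+1}{2k}}\left(\frac{k-1}{2}\right)^{\frac{k-1}{2k}}$ has derivative $\frac{1}{2k^2}\left(2k-\ln\frac{k+1}{k-1}\right)$, which changes sign once, from negative to positive. Hence the maximum defining $\Gamma^*$ is attained at the unique $\kappa>1$ with
\begin{equation}
\label{eqn:kappa}
\ln\frac{\kappa+1}{\kappa-1}=2\kappa~,\qquad \kappa\approx1.1997~.
\end{equation}
Let $\alpha:=\frac{\kappa+1}{2}$ and $P_0:=\alpha(\alpha-1)=\frac{\kappa^2-1}{4}$. For $t\in[0,1]$, define
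\begin{gather*}
f(t):=(\alpha-t)^{\frac{\alpha}{\kappa}}(\alpha-1+t)^{\frac{\alpha-1}{\kappa}}~,\qquad
\varphi(t):=\frac{1-t}{f(t)}~,\\
P(t):=(\alpha-t)(\alpha-1+t)=P_0+t(1-t)~.
\end{gather*}
The function $f$ is the one from~\cite{WW15}. We write $\beta:=1+f(0)=1/\Gamma^*\approx1.9008$.

\begin{claim}
\label{cl:f}
We have $f(t)f(1-t)=P(t)$ and $f'(t)=-tf(t)/P(t)=-\varphi(1-t)$. Moreover, for $t\in[0,1)$,
\[
\varphi'(t)=-\frac{P_0}{f(t)P(t)}<0
\qquad\text{and}\qquad
\frac{1}{\varphi(t)}-\varphi(1-t)=\frac{P_0}{(1-t)f(1-t)}>0~.
\]
In particular, $f$ is concave.
\end{claim}
\begin{proof}
The first identity holds because the two exponents in $f$ sum to one. Logarithmic differentiation gives
\[
\frac{f'(t)}{f(t)}=\frac1\kappa\left(\frac{\alpha-1}{\alpha-1+t}-\frac{\alpha}{\alpha-t}\right)=-\frac{t}{P(t)}~.
\]
The two displayed identities of the claim follow by substitution, using $P(t)-t(1-t)=P_0$. Since $\varphi$ is decreasing, so is $f'$.
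\end{proof}

The next function will determine the sizes of the vertex blocks in Section~\ref{sec:cover}. Let
\[
I(t):=\int_0^t\frac{z}{P(z)^2}\dd z~,\qquad Q(t):=f(t)\,I(t)~.
\]

\begin{claim}
\label{cl:I}
We have $\int_0^1P(t)^{-2}\dd t=2/P_0$, and $I(t)+I(1-t)=1/P(t)$ for all $t\in[0,1]$.
\end{claim}
\begin{proof}
Write $\frac{1}{P(t)}=\frac1\kappa\left(\frac{1}{\alpha-t}+\frac1{\alpha-1+t}\right)$. By \eqref{eqn:kappa}, $\int_0^1P(t)^{-1}\dd t=\frac2\kappa\ln\frac{\alpha}{\alpha-1}=4$. Squaring the partial fractions gives
\[
\int_0^1\frac{\dd t}{P(t)^2}=\frac{1}{\kappa^2}\left(\frac{2}{P_0}+2\cdot4\right)=\frac{2}{P_0}~,
\]
since $1+4P_0=\kappa^2$. By the symmetry $P(t)=P(1-t)$, the value $I(1)$ is half of this integral. So the second identity holds at $t=0$. Both of its sides have derivative $(2t-1)/P(t)^2$.
\end{proof}

\begin{lemma}
\label{lem:math}
The function $Q$ is strictly increasing, with $Q(0)=0$ and $Q(1)=1/f(0)$. For $t\in(0,1)$,
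\[
p(t):=-Q(t)\,\varphi'(t)=Q'(1-t)\left(\frac1{\varphi(t)}-\varphi(1-t)\right)~,
\]
and $\int_0^1p(t)\dd t=1$.
\end{lemma}
\begin{proof}
By Claims~\ref{cl:f} and~\ref{cl:I}, we have $Q(1)=f(1)/P_0=1/f(0)$, and
\[
Q'(t)=\frac{tf(t)}{P(t)}\left(\frac1{P(t)}-I(t)\right)=\frac{t\,I(1-t)}{f(1-t)}~,
\]
which is positive on $(0,1)$. By Claim~\ref{cl:f}, both expressions for $p(t)$ now equal $P_0I(t)/P(t)$. Finally,
\[
\int_0^1p(t)\dd t=\frac{P_0}{2}\int_0^1\frac{I(t)+I(1-t)}{P(t)}\dd t=\frac{P_0}{2}\int_0^1\frac{\dd t}{P(t)^2}=1~.\qedhere
\]
\end{proof}

\section{The Vertex Cover Distribution}
\label{sec:cover}

This section supplies the input to the lifting theorem.

\begin{lemma}
\label{lem:cover}
For every $\rho<\beta$, there is a two-sided distribution $\cD$ with $\on(\cD)>\rho\cdot\off(\cD)$.
\end{lemma}

The construction has three large integer parameters: a resolution $h$, a number of generations $g$, and a scale $\Lambda$. Write $\varphi_i:=\varphi(i/h)$ and $Q_i:=Q(i/h)$. Let $\mu_i:=1/(1+\varphi_i)$, so that $0<\mu_1<\dots<\mu_h=1$. For $1\le j\le h-1$, let
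\[
b_j:=1-\mu_{h-j}~,\qquad c_j:=Q_j-Q_{j-1}~,\qquad \lambda_j:=\frac{c_{h-j}}{Q_j\varphi_j}~.
\]
For $1\le i\le h-1$, these definitions and Claim~\ref{cl:f} give
\begin{equation}
\label{eqn:levels}
b_{h-i}=\varphi_i\mu_i
\qquad\text{and}\qquad
\frac1{b_{h-i}}-\frac1{\mu_{h-i}}=\frac1{\varphi_i}-\varphi_{h-i}>0~.
\end{equation}
In particular, $0<b_j<\mu_j$ for every $j$.

\paragraph{The Walk.}
Let $S:=\{\mu_i,1-\mu_i:1\le i\le h\}$, a set that contains $0$ and $1$. A random walk $W$ on $S$ moves from each interior point to one of the two adjacent points of $S$, with the probabilities that make $W$ a martingale. It stops at $0$ or $1$, which happens almost surely. The \emph{height} of side $L$ is $W$, and the height of side $R$ is $1-W$. The side whose height ends at $1$ \emph{wins}, and the other side \emph{loses}. By optional stopping, a side at height $a$ goes on to reach a given height $a'\in S$, $a'>a$, with probability $a/a'$.

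\paragraph{Blocks.}
Every arriving vertex is adjacent to all earlier vertices of the other side. Vertices arrive in \emph{blocks}. A block has a side, a generation, a class $j\in\{1,\dots,h-1\}$, and a weight $\omega>0$, and it consists of $\lceil\Lambda\omega\rceil$ vertices. A block of class $j$ always arrives when its side has height $b_j$.

\paragraph{Initialization.}
Choose a class $j$ with probability $c_j/Q_{h-1}$, and start the walk at $W=b_j$. A block of generation $1$, class $j$, and weight $Q_{h-1}/b_j$ arrives on side $L$.

\paragraph{Recursive Construction.}
Consider a block of class $j$, weight $\omega$, and generation less than $g$. For each $i$ with $j\le i\le h-1$, it has a child at the first time after its arrival, if any, at which its side has height $\mu_i$. The child arrives immediately on the other side, whose height is then $b_{h-i}$. It belongs to the next generation, and has class $h-i$ and weight $\lambda_i\omega$. We call this a \emph{birth of index $i$}. Blocks born at the same step arrive in a fixed order.

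\paragraph{Final Step.}
When the walk stops, let $U$ be the set of vertices on the winning side. Then $|U|$ further vertices arrive on the losing side, and the instance ends.

\subsection{Basic Properties}

There are at most $h^g$ blocks, and their sizes are bounded, so the instance has at most $T$ vertices for some fixed $T$. To match the format of Section~\ref{sec:prelim}, give each round $t\le T$ one vertex of $L$ and one vertex of $R$. The one on the appropriate side plays the role of the $t$-th arriving vertex, and all unused vertices stay isolated. This defines a two-sided distribution $\cD$.

The constants $\lambda_i$ are chosen so that all generations look the same in expectation.

\begin{claim}
\label{cl:stationary}
In each of the $g$ generations, the expected total weight of the blocks of class $j$ is $c_j/b_j$. In each of the first $g-1$ generations, the expected total weight of the blocks that have a birth of index $i$ is $Q_i/\mu_i$.
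\end{claim}
\begin{proof}
The first statement holds for generation $1$ by construction. Suppose that it holds for some generation less than $g$. A block of class $j\le i$ has a birth of index $i$ with probability $b_j/\mu_i$, conditioned on the history up to its arrival. So the expected weight of these parents is $\sum_{j\le i}c_j/\mu_i=Q_i/\mu_i$. By \eqref{eqn:levels}, the expected weight of their children is $\lambda_iQ_i/\mu_i=c_{h-i}/b_{h-i}$. These children are exactly the blocks of class $h-i$ in the next generation.
\end{proof}

\begin{claim}
\label{cl:off}
We have $0<\off(\cD)\le\E|U|\le\Lambda g/f(0)+h^g$.
\end{claim}
\begin{proof}
The graph has an edge with positive probability, and $U$ is always a vertex cover. Conditioned on the history up to its arrival, a block of class $j$ wins with probability $b_j$. By Claim~\ref{cl:stationary}, the expected winning weight is $g\sum_jc_j\le g\,Q(1)=g/f(0)$. Rounding adds at most one vertex per block.
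\end{proof}

\subsection{Competitive Analysis}

For $1\le i\le h-1$, let
\[
p_i:=\min\left\{Q_i(\varphi_i-\varphi_{i+1}),\ c_{h-i}\left(\frac1{\varphi_i}-\varphi_{h-i}\right)\right\}~.
\]

\begin{claim}
\label{cl:on}
We have $\on(\cD)\ge\E|U|+\Lambda(g-1)\sum_{i=1}^{h-1}p_i$.
\end{claim}
\begin{proof}
Fix a deterministic algorithm. The vertices of the final step have a perfect matching to $U$, so the algorithm buys at least $|U|$ vertices from these two sets. It remains to count the vertices that it buys in losing blocks.

Consider a birth of index $i$ whose parent has weight $\omega$. The parent and the child are completely joined. Hence, once the child has arrived, the algorithm has bought at least one of the two blocks entirely. Which case applies is determined by the history of the walk so far. Call the largest height of a block's side, from the block's arrival onward, its \emph{peak}. We define the \emph{charge} of the birth as follows.
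\begin{itemize}
\item {\bf The parent has been bought entirely.} Charge $\omega$ to the parent if it loses with peak in $[\mu_i,\mu_{i+1})$. The conditional expected charge is
\[
\omega\left(1-\frac{\mu_i}{\mu_{i+1}}\right)=\omega\mu_i(\varphi_i-\varphi_{i+1})\ge\frac{\omega\mu_i}{Q_i}\cdot p_i~.
\]
\item {\bf Otherwise, the child has been bought entirely.} Charge $\lambda_i\omega$ to the child if it loses with peak below $\mu_{h-i}$. By \eqref{eqn:levels}, the conditional expected charge is
\[
\lambda_i\omega\left(1-\frac{b_{h-i}}{\mu_{h-i}}\right)=\frac{\omega\mu_i}{Q_i}\cdot c_{h-i}\left(\frac1{\varphi_i}-\varphi_{h-i}\right)\ge\frac{\omega\mu_i}{Q_i}\cdot p_i~.
\]
\end{itemize}
A block of class $j$ is charged as a child only if its peak is below $\mu_j$. It is charged as the parent in a birth of index $i\ge j$ only if its peak is in $[\mu_i,\mu_{i+1})$. These ranges are disjoint, so each block is charged at most once. Every charged block loses and is bought entirely, and its charge equals its weight. By Claim~\ref{cl:stationary}, the expected total charge is at least $(g-1)\sum_ip_i$.
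\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:cover}]
Fix $t\in(0,1)$. As $h\to\infty$, both terms in the minimum defining $h\cdot p_{\lfloor ht\rfloor}$ tend to $p(t)$, by Lemma~\ref{lem:math}. Fatou's lemma gives $\liminf_{h\to\infty}\sum_ip_i\ge\int_0^1p(t)\dd t=1$. By Claims~\ref{cl:off} and~\ref{cl:on},
\[
\frac{\on(\cD)}{\off(\cD)}\ge1+\frac{\Lambda(g-1)\sum_ip_i}{\Lambda g/f(0)+h^g}~.
\]
Since $\rho<1+f(0)$, the right-hand side exceeds $\rho$ if we first take $h$ and $g$ large, and then take $\Lambda$ large.
\end{proof}

\section{Main Construction}
\label{sec:lift}

We now prove Theorem~\ref{thm:lift}. In this section, $\cD$ is any distribution with $\on>\rho\cdot\off$, and we omit it from the notation.

The construction runs all scenarios of $\cD$ side by side. Most edges join two vertices of the same scenario, so the offline covers of the scenarios cover them. A small hidden set of edges joins scenarios that have the same past but possibly different futures. Covering those edges amounts to solving the online problem, and so they contain a large matching.

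\paragraph{Scenarios.}
By prepending an empty round, we may assume that $E_1=\emptyset$. There are finitely many deterministic algorithms, so $\on$ and $\off$ depend continuously on the probabilities of the inputs in the support. We may therefore assume that these probabilities are rational.

Let $C\ge2$ be a common denominator of all conditional probabilities $\Pr[E_{t+1}\mid E_1,\dots,E_t]$, and let $D:=C^T$. We generate an input of $\cD$ from a uniform \emph{scenario} $\xi\in\Z_D$, using the $t$-th least significant base-$C$ digit of $\xi$ to draw $E_{t+1}$ given $E_1,\dots,E_t$. The resulting set $E_t(\xi)$ depends only on $\xi\bmod C^{t-1}$.

An online cover algorithm that is told $\xi\bmod C^{t-1}$ in round $t$ still pays at least $\on$ in expectation. Indeed, conditioned on the whole input, the digits are independent, and digit $t-1$ is uniform on a set determined by $E_1,\dots,E_t$. So an ordinary randomized algorithm can sample the digits for itself.

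\paragraph{The Scenario Graph.}
Let $H$ be the bipartite graph on $V\times\Z_D$ in which $(u,\xi)$ and $(v,\xi')$ are adjacent if, for some round $t$,
\begin{equation}
\label{eqn:H}
\xi\equiv\xi'\pmod{C^{t-1}}\qquad\text{and}\qquad(u,v)\in E_t(\xi)~.
\end{equation}

\begin{lemma}
\label{lem:konig}
We have $\nu(H)\ge D\cdot\on$.
\end{lemma}
\begin{proof}
Let $A$ be a minimum vertex cover of $H$. By K\H{o}nig's theorem, $|A|=\nu(H)$. Define
\[
A_t(\xi):=\left\{v\in V:(v,\xi')\in A\text{ for all }\xi'\equiv\xi \!\!\pmod{C^{t-1}}\right\}~.
\]
This set depends only on $\xi\bmod C^{t-1}$, and it grows with $t$. If $(u,v)\in E_t(\xi)$, then the copies of $u$ and of $v$ in the residue class of $\xi$ are completely joined in $H$. So $A$ contains all these copies of $u$ or all these copies of $v$, that is, $A_t(\xi)$ covers $(u,v)$.

Thus the sets $A_t(\xi)$ define an online cover algorithm that is told $\xi\bmod C^{t-1}$ in round $t$. In scenario $\xi$, it buys only vertices $v$ with $(v,\xi)\in A$. Its expected cost is at most $|A|/D$, and so $|A|/D\ge\on$.
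\end{proof}

\paragraph{Directions.}
Fix $\delta\in(0,1)$ so small that $\zeta:=3\delta TD|V|^2$ satisfies
\begin{equation}
\label{eqn:zeta}
\on-\zeta>\rho\cdot(\off+\zeta)\qquad\text{and}\qquad\zeta<\eps~.
\end{equation}
Let $K:=\lceil2D/\delta\rceil$. All quantities so far are constants. The only growing parameter is an integer $w$, which we always assume to be sufficiently large. Let $Y:=(\Z_{Dw})^{Kw}$, and write $[m]:=\{1,\dots,m\}$. The next claim is a version of the construction in~\cite{FLNRRS02,GKK12}.

\begin{claim}
\label{cl:gadget}
For some $N=2^{\Theta(w)}$, there are distinct nonzero $0/1$ vectors $a_1,\dots,a_N\in Y$, colorings $\chi_i:Y\to\Z_D$, and sets $B_i\subseteq Y$ with $|B_i|\le\delta|Y|$, such that for all $k\in[D]$:
\begin{enumerate}[(1)]
\item each $\chi_i$ takes every value equally often;
\item $\chi_i(y+ka_i)=\chi_i(y)+k$ for all $i$ and $y$;
\item $\chi_j(y+ka_i)=\chi_j(y)$ whenever $i\ne j$ and $y\notin B_j$.
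\end{enumerate}
\end{claim}
\begin{proof}
Split the coordinates into $w$ groups of size $K$. Let each $a_i$ have a single $1$ in each group, at an independent uniform position. For $i\neq j$, the integer $\langle a_i,a_j\rangle$ is binomial with mean at most $\frac{\delta w}{2D}$. By Hoeffding's inequality, it exceeds $\frac{\delta w}{D}$ with probability at most $\exp(-2w(\frac{\delta}{2D})^2)$. For $N:=\lfloor\exp(w(\frac{\delta}{2D})^2)\rfloor$, a union bound gives a choice with $\langle a_i,a_j\rangle\le\frac{\delta w}{D}$ for all $i\ne j$.

Let $r_i(y)\in\{0,\dots,Dw-1\}$ be the residue of $\langle a_i,y\rangle$ modulo $Dw$, and set
\[
\chi_i(y):=\lfloor r_i(y)/w\rfloor~,\qquad B_i:=\{y:(r_i(y)\bmod w)\ge(1-\delta)w\}~.
\]
For uniform $y$, the residue $r_i(y)$ is uniform. This gives (1) and the bound on $|B_i|$. Adding $ka_i$ to $y$ adds $kw$ to $r_i$ modulo $Dw$, which gives (2). It adds between $0$ and $\delta w$ to $r_j$, which gives (3).
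\end{proof}

\paragraph{The Lifted Graph.}
Let $X:=Y^T$. The vertex set is $V\times X$, of size $n=|V||X|$. Draw independent uniform \emph{secret directions} $J=(J_1,\dots,J_T)\in[N]^T$, and assign to each $x=(x_1,\dots,x_T)\in X$ the scenario
\[
\xi_J(x):=\sum_{t=1}^TC^{t-1}\chi_{J_t}(x_t)\in\Z_D~.
\]
Round $t$ has one \emph{candidate edge} for each $x\in X$, each $(u,v)\in E_t(\xi_J(x))$ with $u\in L$, each direction $i\in[N]$, and each $k\in[D]$. This edge joins
\[
(u,x)\qquad\text{and}\qquad\big(v,(x_1,\dots,x_{t-1},x_t+ka_i,x_{t+1},\dots,x_T)\big)~.
\]
It is \emph{special} if $i=J_t$, and \emph{ordinary} otherwise. The candidates are distinct, because the difference of the two labels determines $t$, $i$, and $k$. Every set of candidates forms a blow-up of $\cD$.

\subsection{Basic Properties}

By Claim~\ref{cl:gadget}(1) applied to $x_1$, each scenario is assigned to exactly $|X|/D$ labels $x$. The first property says that the secret direction of a round is still hidden when that round ends.

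\begin{claim}
\label{cl:hidden}
The set of candidates of round $t$ depends only on $J_1,\dots,J_{t-1}$.
\end{claim}
\begin{proof}
The set $E_t(\xi_J(x))$ depends only on $\xi_J(x)\bmod C^{t-1}$. The terms of $\xi_J(x)$ with index at least $t$ vanish modulo $C^{t-1}$.
\end{proof}

\begin{claim}
\label{cl:large}
For every $J$, the special candidates contain a matching of size at least $\on\cdot|X|$.
\end{claim}
\begin{proof}
Take a maximum matching of $H$. Consider one of its edges, between $(u,\xi)$ and $(v,\xi')$ with $u\in L$, and let $t$ be as in \eqref{eqn:H}. Choose $k\in[D]$ with $kC^{t-1}\equiv\xi'-\xi\pmod D$. By Claim~\ref{cl:gadget}(2), adding $ka_{J_t}$ to $x_t$ maps the labels of scenario $\xi$ injectively to labels of scenario $\xi'$. This gives $|X|/D$ disjoint special candidates between the copies of $u$ in scenario $\xi$ and the copies of $v$ in scenario $\xi'$. Different edges of the matching of $H$ use disjoint sets of vertices. The claim follows from Lemma~\ref{lem:konig}.
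\end{proof}

\begin{claim}
\label{cl:small}
For every $J$, the ordinary candidates have a vertex cover of size at most $(\off+\zeta/3)|X|$.
\end{claim}
\begin{proof}
Let $A^*(\xi)$ be a minimum vertex cover of $\bigcup_tE_t(\xi)$. Select $(v,x)$ if $v\in A^*(\xi_J(x))$, or if $x_t\in B_{J_t}$ for some $t$. This selects at most $(\off+\delta T|V|)|X|$ vertices.

Consider an ordinary candidate of round $t$ between $(u,x)$ and $(v,x')$, with $u\in L$. If $x_t\in B_{J_t}$, then $(u,x)$ is selected. Otherwise, Claim~\ref{cl:gadget}(3) gives $\xi_J(x')=\xi_J(x)$. The pair $(u,v)$ is an edge in this common scenario, so one of the two endpoints is selected.
\end{proof}

\subsection{Analysis of Preemptive Algorithms}

\begin{proof}[Proof of Theorem~\ref{thm:lift}(i)]
Present all candidates. At the end of round $t$, the algorithm holds total value at most $n/2$. By Claim~\ref{cl:hidden}, its fractional matching at this time is independent of $J_t$. So the expected value on the special edges of round $t$ is at most $n/(2N)$, and it can only decrease later.

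The final value on ordinary edges is at most the size of the cover in Claim~\ref{cl:small}. Hence the expected final value is at most
\[
\left(\off+\frac\zeta3+\frac{T|V|}{2N}\right)|X|\le(\off+\zeta)|X|~.
\]
The same bound holds for some fixed $J$. By Claim~\ref{cl:large} and \eqref{eqn:zeta}, it is less than $1/\rho$ times the optimum for that $J$.
\end{proof}

\subsection{Analysis of Streaming Algorithms}

A streaming algorithm could reconstruct the candidates from $J$, so we add randomness to the edges. \emph{Mark} each tuple $(t,i,k,u,v,x)\in[T]\times[N]\times[D]\times L\times R\times X$ with probability $\delta$, independently of the other tuples and of $J$. A candidate is marked if its tuple is marked. For matching, the input consists of the unmarked candidates. For vertex cover, it consists of the marked candidates. The following lemma applies to both inputs.

\begin{lemma}
\label{lem:info}
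Suppose that the algorithm has $s\le\delta^3N|X|$ bits of memory. Fix a round $t$. Let $O_t$ be a set of special candidates of round $t$ that is determined by $J$ and the output. Then
\[
\Pr\big[\,|O_t|\ge\delta|X|\text{ and no member of }O_t\text{ is marked}\,\big]\le2\delta~.
\]
\end{lemma}
\begin{proof}
Let $Z_i$ be the vector of marks of round $t$ and direction $i$, indexed by $(k,u,v,x)$. Let $\Pi$ be the memory state after round $t$. Let $\Sigma$ consist of the algorithm's random string, together with the secret directions and the marks of all other rounds.

By Claim~\ref{cl:hidden}, $J_t$ is independent of $(\Sigma,\Pi,Z_1,\dots,Z_N)$. The vectors $Z_i$ are independent and identically distributed, and they are independent of $\Sigma$. In particular, $Z_{J_t}$ is independent of $(\Sigma,J_t)$. Writing $\MI$ for mutual information in bits, we get
\[
\MI(Z_{J_t};\Pi,\Sigma,J_t)=\frac1N\sum_{i=1}^N\MI(Z_i;\Pi\mid\Sigma)\le\frac1N\,\MI(Z_1,\dots,Z_N;\Pi\mid\Sigma)\le\frac sN~.
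\]

The triple $(\Pi,\Sigma,J_t)$ determines the rest of the stream and the output, and hence it determines $O_t$. Let $q$ be the probability in the lemma. Let $q'$ be the probability of the same event when $Z_{J_t}$ is replaced by a copy that is independent of this triple. Then $q'\le(1-\delta)^{\delta|X|}\le2^{-\delta^2|X|}$.

The mutual information above is the relative entropy between these two joint distributions. By data processing, it is at least the binary relative entropy of $q$ with respect to $q'$, which is at least $q\,\delta^2|X|-1$. Therefore,
\[
q\le\frac{s/N+1}{\delta^2|X|}\le\delta+\frac1{\delta^2|X|}\le2\delta~.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lift}(ii) and (iii)]
Suppose that $s\le\delta^3N|X|$. For matching, let $O_t$ be the set of special candidates of round $t$ that appear in the output. For vertex cover, let $O_t$ be the set of those that have no endpoint in the output. In both cases, if the output is feasible, then no member of $O_t$ is marked.

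There are at most $TD|V|^2|X|$ special candidates. By Chebyshev's inequality, with probability at least $1-\delta$, at most $\frac23\zeta|X|$ of them are marked. Combine this with Lemma~\ref{lem:info} for all $T$ rounds. Except with probability $(2T+1)\delta\le\zeta<\eps$, the following two statements hold together: at most $\frac23\zeta|X|$ special candidates are marked, and if the output is feasible, then $\sum_t|O_t|\le\delta T|X|\le\frac13\zeta|X|$. Assume that they hold and that the output is feasible.
\begin{itemize}
\item {\bf Matching.} By Claim~\ref{cl:large}, the input has a matching of size at least $(\on-\zeta)|X|$. By Claim~\ref{cl:small}, the output has at most $(\off+\zeta)|X|$ edges.
\item {\bf Vertex cover.} By Claim~\ref{cl:small}, the input has a vertex cover of size at most $(\off+\zeta)|X|$. The output covers all but $\frac13\zeta|X|$ edges of the matching in Claim~\ref{cl:large}, so it has at least $(\on-\zeta)|X|$ vertices.
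\end{itemize}
In both cases the algorithm fails, by \eqref{eqn:zeta}. So it succeeds with probability less than $\eps$ on some fixed input.

We conclude that $s>\delta^3N|X|=\Omega(nN)$ is necessary. Since $n=|V|(Dw)^{KTw}$, we have $w=\Theta(\log n/\log\log n)$, and hence $N=n^{\Omega(1/\log\log n)}$. Consecutive values of $w$ give values of $n$ that differ by a factor of $\mathrm{polylog}(n)$. Padding with isolated vertices therefore extends the bound to all large $n$.
\end{proof}

\section{The Streaming Algorithm}
\label{sec:alg}

We run the fractional algorithm of Wang and Wong~\cite{WW15} with finite precision, and store a sparse replacement for its fractional matching. To handle non-bipartite graphs, we show that this fractional matching also satisfies the odd-set constraints.

Assume that $1/\eps\ge2$ is an integer, and let $\eta:=\eps^2/(8n^2)$. The algorithm stores a value $y_u\in[0,1]$, a multiple of $\eta$, for each vertex $u$. When $v$ arrives with earlier neighbors $N(v)$, it proceeds as follows.
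\begin{itemize}
\item Let $\theta$ be the largest multiple of $\eta$ in $[0,1]$ with $\Delta:=\sum_{u\in N(v)}(\theta-y_u)^+\le f(\theta)$.
\item For $u\in N(v)$, let $x_{uv}$ be $(\theta-y_u)^+(1+\varphi(\theta))/\beta$, rounded down to a multiple of $\eta$.
\item Set $y_u:=\max\{y_u,\theta\}$ for $u\in N(v)$, and set $y_v:=1-\theta$.
\end{itemize}
The vector $y$ is always a fractional vertex cover. Let $x_u$ be the total value of the edges at $u$, and let $|x|$ be the total value of all edges. Define $\psi(t):=(t+f(1-t))/\beta$. The next claim is the analysis of~\cite{WW15}, in the form given in~\cite{GKMSW19}. We include the proof to account for the rounding.

\begin{claim}
\label{cl:ww}
After every arrival, $x_u\le\psi(y_u)\le1$ for each vertex $u$. At the end, $\sum_uy_u\le\beta|x|+\eps^2$.
\end{claim}
\begin{proof}
By Claim~\ref{cl:f}, $\psi'=(1+\varphi)/\beta$ is positive and decreasing. Also, $\psi(1)=1$. The arriving vertex receives at most $f(\theta)(1+\varphi(\theta))/\beta=\psi(1-\theta)$. A neighbor with $y_u<\theta$ receives at most $(\theta-y_u)\psi'(\theta)\le\psi(\theta)-\psi(y_u)$. This proves the first statement.

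An arrival increases $\sum_uy_u$ by $\Delta+1-\theta$, and it increases $\beta|x|$ by at least $\Delta+\Delta\varphi(\theta)-2n\eta$. If $\theta=1$, the difference is at most $2n\eta$. Suppose that $\theta<1$. Both $\varphi$ and $|f'|$ are bounded by $1/f(0)<2$, so the maximality of $\theta$ gives $\Delta+n\eta>f(\theta+\eta)\ge f(\theta)-2\eta$. Hence $\Delta\varphi(\theta)\ge1-\theta-2(n+2)\eta$. In either case, the difference is at most $8n\eta$. Summing over the $n$ arrivals completes the proof.
\end{proof}

For a vertex set $B$, let $x(B)$ be the total value of the edges with both endpoints in $B$.

\begin{lemma}
\label{lem:odd}
For every set $B$ of odd size, $x(B)\le(|B|-1)/2$.
\end{lemma}
\begin{proof}
Since $f$ is concave and $f(1/2)=\kappa/2$, every $\theta\in[0,1]$ satisfies
\begin{equation}
\label{eqn:sixfifths}
\psi(\theta)+\psi(1-\theta)\le\frac{1+\kappa}{\beta}<\frac65~.
\end{equation}
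We use induction on $|B|$. Throughout the proof, we consider only edges of positive value inside $B$, and the \emph{load} of a vertex counts only these edges. The \emph{slack} $|B|-2x(B)$ is the sum over $B$ of one minus the load. We must show that it is at least $1$. This is clear if there are no edges, so assume that there is an edge, and hence that $|B|\ge3$.

Call a vertex \emph{active} if it has an edge to an earlier vertex. By Claim~\ref{cl:ww} and \eqref{eqn:sixfifths}, right after an active vertex arrives, its load and the load of any one of its neighbors sum to at most $6/5$. Let $v$ be the last active vertex, and let $a$ be its load. No load changes after $v$ arrives.
\begin{itemize}
\item Suppose that $v$ has exactly one neighbor $u$. Then every edge meets $u$ or lies in $B\setminus\{u,v\}$. By induction, $x(B)\le1+(|B|-3)/2$.
\item Suppose that $v$ has at least two neighbors and $a\ge2/5$. Then $v$ and two of its neighbors contribute slack at least $(1-a)+2(a-1/5)\ge1$.
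\item Suppose that $a<2/5$. If $v$ is the only active vertex, then $x(B)=a<1$. Otherwise, consider the moment just before $v$ arrives. The previous active vertex and one of its neighbors contribute slack at least $4/5$, and $v$ contributes $1$. The edges of $v$ then reduce the slack by $2a<4/5$.\qedhere
\end{itemize}
\end{proof}

\paragraph{Sparsification.}
In place of $x$, the algorithm stores the nonzero entries of a vector $z$. A new edge $e$ enters with $z_e=x_e$. Call an edge \emph{loose} if $0<z_e<\eps^2$. Form an auxiliary bipartite graph with two copies of each vertex, in which a loose edge joins the first copy of its earlier endpoint to the second copy of its later endpoint. While this graph has a cycle, alternately increase and decrease $z$ along the cycle by a common amount, until some edge reaches $0$ or $\eps^2$.

This operation preserves the total value at every vertex, and keeps all values multiples of $\eta$. After each arrival is processed, fewer than $2n$ edges are loose, and at most $n/(2\eps^2)$ edges have $z_e\ge\eps^2$. Including $y$ and the neighbor list of the current vertex, the algorithm uses $O(\eps^{-2}n\log(n/\eps))$ bits. At the end, it outputs a maximum matching of the support of $z$.

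\begin{lemma}
\label{lem:alg}
The output has at least $(1-\eps)\Gamma^*\nu(G)$ edges.
\end{lemma}
\begin{proof}
Only loose edges are ever modified, so $z_e\le x_e+\eps^2$ for every edge $e$. Let $B$ be a set of odd size. If $|B|\le1/\eps$, then Lemma~\ref{lem:odd} gives
\[
z(B)\le\frac{|B|-1}2+\eps^2\binom{|B|}2\le(1+\eps)\frac{|B|-1}{2}~.
\]
If $|B|>1/\eps$, then $z(B)\le|B|/2\le(1+\eps)(|B|-1)/2$. By Edmonds' theorem~\cite{Edm65}, a nonnegative vector that satisfies the degree constraints and the odd-set constraints is a convex combination of matchings. Applying it to $z/(1+\eps)$, we find a matching of size at least $|z|/(1+\eps)=|x|/(1+\eps)$ in the support of $z$.

We may assume that $\nu(G)\ge1$. Since $y$ is a fractional vertex cover, Claim~\ref{cl:ww} gives $\beta|x|\ge\nu(G)-\eps^2\ge(1-\eps^2)\nu(G)$. The lemma follows.
\end{proof}

\section{Proofs of Theorems~\ref{thm:stream} and~\ref{thm:preempt}}
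\label{sec:main}

We may assume that $\eps$ is small. Let $\rho:=\max\{1/(\Gamma^*+\eps),\,\beta-\eps\}$, so that $1\le\rho<\beta$. Lemma~\ref{lem:cover} gives a two-sided distribution $\cD$ with $\on(\cD)>\rho\cdot\off(\cD)$. Its blow-ups are bipartite vertex arrival instances with known sides. Theorem~\ref{thm:lift}(i) therefore gives Theorem~\ref{thm:preempt}. Parts (ii) and (iii) give Theorem~\ref{thm:stream}(a) for matching and for vertex cover.

For matching, Theorem~\ref{thm:stream}(b) follows from Lemma~\ref{lem:alg}. For vertex cover in a bipartite graph with at least one edge, Claim~\ref{cl:ww} gives
\[
\sum_uy_u\le\beta|x|+\eps^2\le(\beta+\eps)\,\tau(G)~.
\]
The algorithm additionally stores a spanning forest, from which it recovers a bipartition $L\cup R$ at the end. For every $r\in(0,1)$, the set $\{u\in L:y_u\ge r\}\cup\{v\in R:y_v\ge1-r\}$ is a vertex cover. Its average size over $r$ is $\sum_uy_u$, and the algorithm outputs the smallest of these sets. This completes both proofs.

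\end{document}
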